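\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Red}{Red}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\SL}{SL}
\newcommand{\g}{\mathfrak g}
\newcommand{\Af}{\mathbb A}
\newcommand{\GG}{\mathbb G}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
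\newcommand{\cL}{\mathcal L}

\title[Elliptic bundles and $E_8$]{Tori of elliptic bundles and Galois cohomology of $E_8$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Serre's Conjecture II for groups of type $E_8$ over the function field of an elliptic curve defined over any field of characteristic $0$ and cohomological dimension at most $1$, such as $\QQ^{ab}$. We also prove Colliot-Th\'el\`ene's Hasse principle for the split group $E_8$ over the function field of an elliptic curve defined over a number field. Both results come from a reduction to torsors under tori over the field of constants. We conclude with an application to embeddings of maximal tori.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a field of characteristic $0$, let $C$ be a smooth projective geometrically connected $k$-curve and let $G$ be the split group of type $E_8$. By a theorem of Gille and Lee \cite{GL}, which builds on \cite{G2,Rg}, a homogeneous space under a quasi-split group over $k(C)$ has a rational point when its geometric stabilizers are maximal tori. For a form of $E_8$, the existence of points on all such spaces is equivalent to being split. Two well-known conjectures predict when this happens.

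\smallskip
(1) (Serre's Conjecture II for $k(C)$ \cite{Se}.) If $\cd(k)\le 1$, then $H^1(k(C),G)=1$.

\smallskip
(2) (Colliot-Th\'el\`ene, see \cite{PP}.) If $k$ is a number field, then the map $H^1(k(C),G)\to\prod_vH^1(k_v(C),G)$ has trivial kernel.

\smallskip
Both conjectures are made for all semisimple simply connected groups. Serre's conjecture is known for classical groups \cite{BP} and for quasi-split groups without factors of type $E_8$ \cite{G1}. Cases of the second conjecture for classical groups are treated in \cite{PP}.

For $E_8$ and the projective line, both statements follow from the fact that torsors over the affine line are constant \cite{RR}. In positive genus, the earlier results known to us impose a further condition on $k$. Harder treated finite fields \cite{H3}. De Jong, He and Starr \cite{dJHS} treated function fields of curves over algebraically closed fields, using the existence of $k$-points on rationally connected varieties. Gille \cite{G1} treated torsors split by cyclic extensions of degree $2$, $3$ or $5$. These results do not cover $k=\QQ^{ab}$, which is not known to be a $C_1$ field.

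We prove (1) and (2) for every elliptic curve.

\begin{theorem}\label{thm_intro}
Let $C$ be an elliptic curve over $k$.

\smallskip
\noindent{\rm (1)} If $\cd(k)\le1$, then $H^1(k(C),G)=1$. Equivalently, every $k(C)$-group of type $E_8$ is split.

\smallskip
\noindent{\rm (2)} If $k$ is a number field, a $G$-torsor over $k(C)$ which is trivial over $k_v(C)$ for every place $v$ is trivial.
\end{theorem}

Assertion (1) extends to curves of genus one whose index is prime to $5$ (Corollary \ref{cor_index}). It implies that, for an elliptic curve over a number field, every $k(C)$-group of type $E_8$ is split by a cyclotomic extension (Corollary \ref{cor_cyc}). This answers for these fields the question of splitting by abelian extensions raised in \cite{CGR}. Assertion (2) gives a local-global principle with respect to discrete valuations and orderings (Corollary \ref{cor_val}).

We now explain the method. Steinberg \cite{St} proved Serre's Conjecture I by comparing a regular element with a cross section, the difference being a torsor under a torus. Over $k(C)$ such a torsor need not be trivial. We apply the same idea to the whole bundle on $C$. After a modification at one point, its automorphism group is a torus of rank $8$ defined over $k$. The cross section is supplied by the parabolic construction of Friedman, Morgan and Witten \cite{FMW,FM2}, see also \cite{HS}. That construction is the essential geometric input, and we take it from those papers.

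What we add is the arithmetic consequence (Theorem \ref{thm_main}): the generic triviality of a bundle is controlled by a family of torsors under tori over an affine $k$-space, whose fibers stay geometrically integral in codimension one. Over a number field this is the setting of the fibration method \cite{Sk,Ha}.

We do not prove either conjecture for curves of genus at least $2$. A general bundle on such a curve has no nontrivial automorphism, and our argument does not apply.

\medskip

\noindent{\bf Notation.} All fields have characteristic $0$.

(a) We put $\g=\Lie(G)$. We fix a split maximal torus $T_0$ with cocharacter lattice $\Lambda$ and Weyl group $W$. The lattice $\Lambda$ is self-dual, and roots and coroots are primitive vectors. Since $G=\Aut(G)$, the set $H^1(F,G)$ classifies the $F$-groups of type $E_8$.

(b) We denote by $Q=L\ltimes U$ the standard maximal parabolic subgroup attached to the trivalent vertex of the Dynkin diagram, and by $\varpi:L\to\GG_m$ the corresponding fundamental weight. Its kernel is $\SL_2\times\SL_3\times\SL_5$, so that
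\begin{equation}\label{eq_Q}
H^1(F,Q)=1\quad\text{for every field $F$.}
\end{equation}

(c) A {\it bundle} is a $G$-torsor over $C$ or over a base change of $C$, and $\ad(P)$ is its adjoint vector bundle. When $C$ has genus one, the stack $\Bun_G$ of bundles is smooth and geometrically irreducible of dimension $0$. Unless otherwise stated, $C$ is an elliptic curve with origin $o$.

\section{Generalities on bundles over an elliptic curve}

In this section $k$ is algebraically closed. The two theorems below are proved over $\CC$ in the references, and hold over $k$ by the Lefschetz principle.

A point $\lambda$ of the abelian variety $\Pic^0(C)\otimes\Lambda$ defines a $T_0$-torsor of degree $0$, hence a bundle $P_\lambda$. We denote by $W_\lambda$ its stabilizer in $W$.

\begin{theorem}[{\cite{FM1}, see also \cite{La}}]\label{thm_FM1}
The coarse moduli space of semistable bundles is $\cM=(\Pic^0(C)\otimes\Lambda)/W$.

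The group $H_\lambda=\Aut(P_\lambda)$ is the reductive subgroup of $G$ generated by $T_0$, by representatives of $W_\lambda$, and by the root groups of the roots $\alpha$ with $\alpha(\lambda)=0$.

The semistable bundles above the image of $\lambda$ correspond to the $H_\lambda$-orbits of nilpotent elements $e\in\Lie(H_\lambda)$. The automorphism group of such a bundle is the centralizer of $e$ in $H_\lambda$.
\end{theorem}

A semistable bundle is {\it regular} if its automorphism group has dimension $8$. Above each point of $\cM$ there are finitely many bundles. Exactly one of them is regular, and the others have automorphism groups of dimension at least $10$.

\begin{theorem}[{\cite{FM2}}]\label{thm_FM2}
Up to isomorphism there is a unique semistable $L$-torsor $\eta$ over $C$ with $\varpi(\eta)\cong\cO(-o)$. Its automorphism group is the center $\GG_m$ of $L$.

The liftings of $\eta$ to $Q$ have no nontrivial automorphism inducing the identity of $\eta$, and they have a fine moduli space $V\cong\Af^9$. The group $\GG_m$ acts linearly on $V$ with weights $1,2,2,3,3,4,4,5,6$.

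The bundle $P_x$ induced by $x\in V$ is unstable if $x=0$, and regular semistable otherwise. The resulting morphism $(V\setminus 0)/\GG_m\to\cM$ is an isomorphism.
\end{theorem}

\begin{definition}
A bundle is {\it good} if it is regular semistable and its image in $\cM$ satisfies the following conditions.

\smallskip
(i) The corresponding $\GG_m$-orbit in $V$ is free.

(ii) The group $W_\lambda$ is trivial or generated by one reflection.

\smallskip
\noindent A good bundle is {\it very good} if $W_\lambda$ is trivial.
\end{definition}

\begin{lemma}\label{lem_good}
{\rm (1)} The good bundles form an open substack of $\Bun_G$ whose complement has codimension at least $2$. The very good bundles form a dense open substack.

\smallskip
\noindent{\rm (2)} The automorphism group of a good bundle is connected. A very good bundle is isomorphic to some $P_\lambda$, and its automorphism group is $T_0$.
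\end{lemma}

\begin{proof}
(1) Semistability and regularity are open conditions. In view of the weights, (i) fails on a closed subset of $\cM$ of codimension at least $2$. Condition (ii) fails exactly when $\lambda$ is fixed by some $w\neq1$ which is not a reflection. This is also a closed condition of codimension at least $2$. The semistable bundles above these two subsets form a substack of dimension at most $6-8=-2$. The non-regular semistable bundles form a substack of dimension at most $8-10=-2$.

An unstable bundle has a reduction to a maximal parabolic subgroup $Q'$ for which the vector bundle attached to the nilradical has degree $m>0$. The stack of $Q'$-torsors of that degree has dimension $-m$. The integer $m$ is a multiple of the Fano index of $G/Q'$, so $m\ge2$.

The last assertion holds because $W$ acts freely on a dense open subset of $\Pic^0(C)\otimes\Lambda$.

\smallskip
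\noindent(2) Since $\alpha^\vee$ is primitive, $s_\alpha$ fixes $\lambda$ if and only if $\alpha(\lambda)=0$. If $W_\lambda=1$, then $H_\lambda=T_0$. If $W_\lambda=\langle s_\alpha\rangle$, then $H_\lambda$ is connected with roots $\pm\alpha$. The centralizer of a nonzero nilpotent element is then $\ker(\alpha)\times\GG_a$, which is connected because $\alpha$ is primitive.
\end{proof}

\section{Reduction functors}

The field $k$ is now arbitrary. The notions of good and very good bundles are invariant under the Galois group, and we apply them to geometric fibers.

\subsection{Minimal reductions}

Let $B$ be a $k$-scheme of finite type and let $P$ be a bundle over $C\times B$. A reduction of $P$ to $Q$ is {\it minimal} if the induced $L$-torsor $\eta'$ is semistable on the geometric fibers and $\varpi(\eta')$ has the same class as $\cO(-o)$ in the Picard scheme of $C$.

The functor of minimal reductions is represented by a $B$-scheme $\Red(P)$ of finite type. Indeed it is a locally closed subscheme of the scheme of sections of $P/Q$ of a fixed degree.

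\begin{proposition}\label{prop_red}
{\rm (1)} If all fibers of $P$ are good, then $\Red(P)\to B$ is smooth and surjective with geometrically integral fibers.

\smallskip
\noindent{\rm (2)} Let $P$ be a very good bundle over $C_F$, where $F/k$ is a field extension. Let $Y$ be the fiber of $\Pic^0(C)\otimes\Lambda\to\cM$ above the image of $P$; it is a $W$-torsor over $F$. Then $T=\Aut(P)$ is the twist of $T_0$ by $Y$, and $\Red(P)$ is a $T$-torsor.
\end{proposition}

\begin{proof}
(1) We can assume that $k$ is algebraically closed. We have $h^1(\ad\eta)=h^0(\ad\eta)=1$, so the deformations of $\eta$ are those of the line bundle $\varpi(\eta)$. By Theorem \ref{thm_FM2}, the stack of $Q$-torsors satisfying the two conditions above is therefore $[V/\GG_m]$. Hence $\Red(P)\to B$ is a base change of
\[
\rho:[V/\GG_m]\longrightarrow\Bun_G .
\]

Let $x\in V$ be such that $P_x$ is good. Near $x$ the stack $[V/\GG_m]$ is a smooth variety of dimension $8$, and the composite of $\rho$ with the map to $\cM$ is an open immersion. Thus the differential of $\rho$ at $x$ is injective. Its target $H^1(C,\ad P_x)$ has the same dimension as $H^0(C,\ad P_x)$, namely $8$. So the differential is bijective and $\rho$ is smooth at $x$.

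If $P'$ is a good bundle, the points $x$ with $P_x\cong P'$ form exactly one $\GG_m$-orbit, and this orbit is free. The fiber of $\rho$ at $P'$ is therefore in bijection with $\Isom(P_x,P')$. In other words, $\Aut(P')$ acts simply transitively on it. It is integral by Lemma \ref{lem_good}.(2).

\smallskip
\noindent(2) A geometric point $\lambda$ of $Y$ gives an isomorphism $P\cong P_\lambda$ over $\overline F$, unique up to $T_0$. It therefore gives a well-defined isomorphism $T_{\overline F}\cong T_{0,\overline F}$. Replacing $\lambda$ by $w\lambda$ composes this isomorphism with $w$. This proves the first assertion, and the second follows from the proof of (1).
\end{proof}

\subsection{Modifications at the origin}

We identify the completed local ring of $C$ at $o$ with $k[[t]]$. Let $P$ be a bundle over $C$ equipped with a trivialization over $k[[t]]$.

For a $k$-algebra $R$ and $h\in G(R((t)))$, we denote by $P\cdot h$ the bundle over $C_R$ obtained by gluing $P|_{C\setminus o}$ with the trivial bundle over $R[[t]]$ by means of $h$ \cite{BL}. It coincides with $P$ outside $o$, and its isomorphism class depends only on the coset $h\,G(R[[t]])$.

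A {\it word} is an expression
\[
h(b)=\exp(b_1t^{m_1}e_1)\cdots\exp(b_nt^{m_n}e_n),\qquad b\in\Af^n,
\]
where the $m_i$ are integers and the $e_i\in\g(k)$ are nilpotent. It defines a morphism $\Af^n\to\Bun_G$, $b\mapsto P\cdot h(b)$. Words are multiplied by concatenation, with independent variables. Since $h(0)=1$, the family defined by a product of words contains the family defined by each factor.

\begin{lemma}\label{lem_reach}
Let $F/k$ be a field extension and let $P'$ be a bundle over $C_F$. If $P_F$ and $P'$ are generically trivial, there are a word $h$ and a point $b\in\Af^n(F)$ such that $P'\cong P\cdot h(b)$.
\end{lemma}

\begin{proof}
A generically trivial torsor under a split simply connected group over a Dedekind ring is trivial \cite{H1}. We apply this to $C_F\setminus o$ and to $F[[t]]$, and obtain $P'\cong P\cdot g$ with $g\in G(F((t)))$.

The element $g$ is a product of root elements $\exp(f_ie_{\alpha_i})$ with $f_i\in F((t))$. The subgroup $G(F[[t]])$ is open, so we can replace the $f_i$ by Laurent polynomials without changing the coset of $g$. Writing each $f_i$ as a sum of monomials gives the required word.
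\end{proof}

\begin{lemma}\label{lem_smooth}
Every word $h$ is the initial segment of a word $h'$ whose associated morphism $\Af^{n'}\to\Bun_G$ is smooth outside a closed subset of codimension at least $2$.
\end{lemma}

\begin{proof}
We compute at $\overline k$-points. Let $\Gamma\subset\g((t))$ be the space of sections of $\ad(P)$ over $C\setminus o$. For $g\in G(\overline k((t)))$ and $m\in\ZZ$ we have
\begin{equation}\label{eq_H1}
H^1\bigl(C,\ad(P\cdot g)(-m\,o)\bigr)=\g((t))\big/\bigl(\Gamma+t^m\Ad(g)\g[[t]]\bigr).
\end{equation}

We say that a word $f$ is {\it $m$-ample at $b$} if the elements $(\partial f/\partial b_i)(b)\,f(b)^{-1}$ span the space \eqref{eq_H1} for $g=f(b)$. This is an open condition on $b$. For $m=0$ these elements are the images of the coordinate vectors under the Kodaira--Spencer map. Hence the morphism defined by $f$ is smooth at the points where $f$ is $0$-ample.

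By Serre's vanishing theorem, each word $f$ has an integer $M\ge0$ such that
\begin{equation}\label{eq_M}
\Gamma+t^{-M}\Ad(f(b))\g[[t]]=\g((t))\quad\text{for all $b$.}
\end{equation}
We fix a basis of $\g$ consisting of nilpotent elements. For $i\le j$, let $u_{i,j}$ be a word having one factor $\exp(bt^le)$ for each $e$ in this basis and each $l$ with $i\le l<j$. We make the following choices in order.

\smallskip
(a) Choose $M$ satisfying \eqref{eq_M} for $h$, and put $h_1=h\,u_{-M,0}$.

(b) Choose $M_1$ satisfying \eqref{eq_M} for $h_1$, and put $u=u_{-M_1,0}$. Let $\Af^r$ be its space of parameters.

(c) Choose $m\ge 0$ such that $t^m\g[[t]]\subset\Ad(u(c))\g[[t]]$ for all $c\in\Af^r$.

(d) Put $h_2=h_1\,u_{0,m}$ and $h'=h_2\,u$.

\smallskip
By (a), the word $h_2$ is $m$-ample at the points where the parameters of $u_{-M,0}$ and $u_{0,m}$ vanish. So the set $D$ where it is not $m$-ample is a proper closed subset.

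If $b\notin D$, then (c) gives $t^m\Ad(h_2(b))\g[[t]]\subset\Ad(h'(b,c))\g[[t]]$ for all $c$. The derivatives with respect to $b$ then show that $h'$ is $0$-ample at $(b,c)$.

The word $u_{0,m}$ takes its values in $G(\overline k[[t]])$, so $M_1$ also satisfies \eqref{eq_M} for $h_2$. The derivatives with respect to $c$ then show that $h'$ is $0$-ample at $(b,0)$ for every $b$.

The set where $h'$ is not $0$-ample is therefore a closed subset of $D\times\Af^r$ which does not meet $D\times\{0\}$. It has codimension at least $2$.
\end{proof}

\subsection{The main result}

\begin{theorem}\label{thm_main}
Let $P$ be a bundle over $C$ trivialized over $k[[t]]$. Every word can be extended to a word $h$, with parameter space $\Af^n$, having the following properties. Let $B'\subset B\subset\Af^n$ be the open subsets where $P\cdot h(b)$ is respectively very good and good, and let $Z\to B$ be the scheme of minimal reductions of this family.

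\smallskip
\noindent{\rm (1)} The complement of $B$ has codimension at least $2$, and $B'$ is not empty.

\smallskip
\noindent{\rm (2)} The morphism $Z\to B$ is smooth and surjective with geometrically integral fibers. For a field $F\supset k$ and $b\in B'(F)$, the fiber $Z_b$ is a torsor under an $F$-torus $T_b$, which is the twist of $T_0$ by a $W$-torsor $Y_b$. The $Y_b$ are the fibers of a $W$-torsor $Y\to B'$.

\smallskip
\noindent{\rm (3)} If $Z(F)\neq\emptyset$, then $P$ is trivial over $F(C)$.
\end{theorem}

\begin{proof}
We extend the given word by Lemma \ref{lem_smooth}. A smooth morphism is open and preserves codimensions under pull-back, so (1) follows from Lemma \ref{lem_good}.(1). Assertion (2) is Proposition \ref{prop_red}.

If $Z_b(F)\neq\emptyset$, then $P\cdot h(b)$ has a reduction to $Q$, and it is generically trivial by \eqref{eq_Q}. Its generic fiber is that of $P_F$, whence (3).
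\end{proof}

\subsection{Extending torsors to the curve}

The next lemma is a standard consequence of Bruhat--Tits theory \cite{BT}.

\begin{lemma}\label{lem_local}
Let $\kappa$ be a field and let $G'$ be a $\kappa((t))$-group of type $E_8$. Then $G'$ is split in each of the following cases.

\smallskip
{\rm (i)} $\cd(\kappa)\le1$.

{\rm (ii)} $\kappa$ is a number field, and $G'$ splits over $\kappa_w((t))$ for every place $w$.
\end{lemma}

\begin{proof}
The group $G'$ splits over the maximal unramified extension \cite{St}. Let $H$ be the reductive quotient of the special fiber of a parahoric group scheme of $G'$. Its formation commutes with extensions of $\kappa$.

If $G'$ is split, then $H$ is split. Conversely, suppose that $H$ is quasi-split. A Borel subgroup of $H$ defines an Iwahori subgroup of $G'$, whose reductive quotient is a $\kappa$-torus of rank $8$. The Galois group acts on its characters through automorphisms of the extended Dynkin diagram of $E_8$, hence trivially. This split torus lifts to $G'$, so $G'$ is split.

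In case (i), $H$ is quasi-split by \cite{St}. In case (ii), $H$ is split over every $\kappa_w$. It is then quasi-split by the Hasse principle for the variety of Borel subgroups \cite[Satz 4.3.3]{H2}, \cite{Ch}.
\end{proof}

Let $E$ be a $G$-torsor over $k(C)$ satisfying the hypothesis of either part of Theorem \ref{thm_intro}. By Lemma \ref{lem_local}, it is trivial over the completion of $k(C)$ at every closed point.

We spread $E$ out to an open subset of $C\setminus o$ and glue in the trivial bundle at the missing points. Thus $E$ is the generic fiber of a bundle $P$ trivialized over $k[[t]]$, to which Theorem \ref{thm_main} applies.

\section{The case of a field of dimension one}

\begin{proof}[Proof of Theorem \ref{thm_intro}.{\rm(1)}]
Let $P$ be as above. Since $k$ is infinite, there is a point $b\in B'(k)$. We have $H^1(k,T_b)=1$ because $\cd(k)\le1$. Hence $Z_b(k)\neq\emptyset$, and $E$ is trivial by Theorem \ref{thm_main}.(3).
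\end{proof}

\begin{corollary}\label{cor_cyc}
Let $C$ be an elliptic curve over a number field $k$. Every $k(C)$-group of type $E_8$ splits over $k(\mu_N)(C)$ for some $N$.
\end{corollary}

\begin{proof}
The field $k(\mu_\infty)$ has cohomological dimension at most $1$ \cite[II.3.3]{Se}.
\end{proof}

\begin{corollary}\label{cor_index}
Assume that $\cd(k)\le1$. Let $C$ be a $k$-curve of genus one whose index is prime to $5$. Then $H^1(k(C),G)=1$.
\end{corollary}

\begin{proof}
Let $J$ be the Jacobian of $C$.

\smallskip
\noindent{\it Reduction to index prime to $30$.} The $\{2,3\}$-primary part of $[C]\in H^1(k,J)$ comes from $H^1(k,J[N])$ with $N=2^a3^b$. It is killed by a Galois extension whose group embeds in $(\ZZ/N)^2\rtimes{\rm GL}_2(\ZZ/N)$. This group is solvable, and its order is divisible only by $2$ and $3$.

By \cite{G1}, a $G$-torsor over a field of cohomological dimension at most $2$ is trivial if it is split by a cyclic extension of degree $2$ or $3$. We can therefore assume that the order $n$ of $[C]$ is prime to $30$. Since ${\rm Br}(k)=0$, there is a divisor $D$ of degree $n$ on $C$.

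\smallskip
\noindent{\it Reduction to a torus.} Let $E$ be a $G$-torsor over $k(C)$. By Lemma \ref{lem_local} it extends to a bundle $P$ trivialized over the completed local ring at a closed point $x$.

We modify $P$ at $x$ by products of elements $\exp(bt^le)$, with $e\in\g\otimes k(x)$ nilpotent. As in \eqref{eq_H1}, a suitable product defines a morphism from an affine space to $\Bun_G$ which is smooth at $0$, hence dominant. So we can assume that $P$ is geometrically isomorphic to $P_\lambda$ with $W_\lambda=1$.

The orbit of $\lambda$ is a $W$-torsor $Y$ over $k$. Let $T$ be the twist of $T_0$ by $Y$, so that $\lambda$ defines a $k$-point of $J\otimes X_*(T)$. Since $H^1(k,T)=H^2(k,T)=0$, the $T$-torsors of degree $0$ over $C$ are classified by the $k$-points of this abelian variety. The same holds over $J$. Let $\cL$ and $\cL_J$ be the torsors over $C$ and $J$ attached to $\lambda$.

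By \cite{G2,Rg} there is an embedding $T\to G$ of type $Y$. The bundles $P$ and $\cL\wedge^TG$ are geometrically isomorphic with automorphism group $T$. They are therefore isomorphic.

\smallskip
\noindent{\it Conclusion.} The group $H^1(k(C),T)$ is killed by $|W|=2^{14}3^55^27$, and we claim that it has no $7$-torsion. A Sylow $7$-subgroup of $W$ lies in $W(A_8)=S_9$. The $S_9$-lattices $\Lambda\oplus\ZZ$ and $\ZZ^9$ become isomorphic after inverting $3$. The claim follows from Hilbert's Theorem 90 by restriction and corestriction.

We can thus choose $m\ge1$ such that $mn-1$ kills $H^1(k(C),T)$. Let $f:C\to J$ be the morphism $y\mapsto m(ny-D)$. Then $f^*\cL_J\cong\cL^{mn}$, which is generically isomorphic to $\cL$. So $E$ is the generic fiber of $f^*(\cL_J\wedge^TG)$. The bundle $\cL_J\wedge^TG$ is generically trivial by Theorem \ref{thm_intro}.(1), and $f$ is dominant. Hence $E$ is trivial.
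\end{proof}

\section{The case of a number field}

\subsection{Generic tori}

The following is a case of a theorem of Klyachko \cite{Kl}. We include the short proof.

\begin{lemma}\label{lem_sha}
Let $k$ be a number field and let $T$ be the twist of $T_0$ by a connected $W$-torsor over $k$. Then $T$-torsors satisfy the Hasse principle.
\end{lemma}

\begin{proof}
By global duality and Chebotarev's theorem \cite{Sa}, it is enough to show that a class of $H^2(W,\Lambda)=H^1(W,\Lambda\otimes\QQ/\ZZ)$ vanishes if it vanishes on all cyclic subgroups.

Let $c$ be a $1$-cocycle representing such a class. For each simple reflection $s_i$, the value $c(s_i)$ lies in the image of $1-s_i$. Hence $c(s_i)=\alpha_i^\vee\otimes x_i$ with $x_i\in\QQ/\ZZ$. Choose $y\in\Lambda\otimes\QQ/\ZZ$ with $\alpha_i(y)=x_i$ for all $i$. The cocycle $w\mapsto c(w)-(1-w)y$ vanishes on the $s_i$, so it is zero.
\end{proof}

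\subsection{The Hasse principle}

\begin{proof}[Proof of Theorem \ref{thm_intro}.{\rm(2)}]
Let $P$ be a bundle extending the torsor, trivialized over $k[[t]]$. We use the notation of Theorem \ref{thm_main}. We shall extend the word several times; the points already constructed are kept by setting the new parameters equal to $0$.

\smallskip
\noindent{\it Step 1: a fiber with Galois group $W$.} We embed $k$ in $\CC$ and put $F=\CC(V)$. The bundle over $C_F$ attached to the generic point of $V$ is very good, and it is generically trivial by \eqref{eq_Q}. Its $W$-torsor is connected, because $\Pic^0(C)\otimes\Lambda$ is irreducible and $\CC(\cM)$ is algebraically closed in $F$.

The bundle $P$ is trivial over $\CC(C)$ by \cite{St}. By Lemma \ref{lem_reach} we can therefore choose the word so that $Y\to B'$ has a connected fiber. Then $Y$ is connected. Hilbert's irreducibility theorem gives $b_1\in B'(k)$ such that $Y_{b_1}$ is connected.

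The variety $Z_{b_1}$ is geometrically integral. So there is a finite set $S$ of places, containing the archimedean ones, such that $Z_{b_1}(k_v)\neq\emptyset$ for $v\notin S$.

\smallskip
\noindent{\it Step 2: local points at $S$.} Let $v\in S$. Since $C(k_v)$ is infinite, there is $\lambda\in\Pic^0(C)(k_v)\otimes\Lambda$ such that $P_\lambda$ is very good. This bundle is generically trivial and its automorphism group is the split torus $T_0$. Thus $\Red(P_\lambda)(k_v)\neq\emptyset$.

We apply Lemma \ref{lem_reach} at each $v\in S$, and then Theorem \ref{thm_main} to the product of the words obtained so far. This gives points $b_v\in B'(k_v)$ with $Z_{b_v}(k_v)\neq\emptyset$ for all $v\in S$.

\smallskip
\noindent{\it Step 3: restriction to a line.} As $Z\to B$ is smooth, the image of $Z(k_v)$ in $B(k_v)$ is open. The set $\Af^n\setminus B$ has codimension at least $2$, so the lines joining $b_1$ to it are contained in a hypersurface. By weak approximation there is $b_2\in B'(k)$, different from $b_1$, which lies outside this hypersurface and satisfies $Z_{b_2}(k_v)\neq\emptyset$ for all $v\in S$.

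The line through $b_1$ and $b_2$ is contained in $B$. We identify it with $\Af^1$, and let $X\to\Af^1$ be the restriction of $Z$. This morphism is smooth, and all its fibers are geometrically integral.

\smallskip
\noindent{\it Step 4: the fibration method.} We choose further places as follows.

By spreading out, the Lang--Weil estimates and Hensel's lemma, there is a finite set $S_1\supset S$ such that $X_s(k_v)\neq\emptyset$ for all $v\notin S_1$ and all $s\in\cO_v$.

The generic fiber of $X\to\Af^1$ is a torsor under a torus, so it has a point over $\overline k(\Af^1)$ by Tsen's theorem. This gives a rational section defined over a finite Galois extension $k'/k$. We choose a place $v_0\notin S_1$ which splits completely in $k'$. Then $X_s(k_{v_0})\neq\emptyset$ for all but finitely many $s\in k$.

By Chebotarev's theorem there is a finite set $S_2$ of places, disjoint from $S_1\cup\{v_0\}$ and unramified in $Y_{b_1}$, whose Frobenius elements meet every conjugacy class of $W$.

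Strong approximation away from $v_0$ now gives infinitely many $s\in k$ such that

\smallskip
(a) $s$ is close to $b_2$ at the places of $S$;

(b) $s$ is close to $b_1$ at the places of $(S_1\setminus S)\cup S_2$;

(c) $s$ is integral at all other places except $v_0$.

\smallskip
\noindent Discarding finitely many values, we obtain $s\in B'(k)$ with $Z_s(k_v)\neq\emptyset$ for every place $v$.

For $v\in S_2$, the torsors $Y_s$ and $Y_{b_1}$ are isomorphic over $k_v$. The Galois group of $Y_s$ thus meets every conjugacy class of $W$, so it is equal to $W$. Lemma \ref{lem_sha} gives $Z_s(k)\neq\emptyset$, and we conclude by Theorem \ref{thm_main}.(3).
\end{proof}

\begin{corollary}\label{cor_val}
Let $C$ be an elliptic curve over a number field $k$. A $G$-torsor over $k(C)$ is trivial if it is trivial over every real closure of $k(C)$ and over the completion of $k(C)$ at every discrete valuation.
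\end{corollary}

\begin{proof}
We check that the torsor $E$ is trivial over each $k_v(C)$. If $v$ is complex, this follows from \cite{St}. If $v$ is real, it follows from the Hasse principle for fields of virtual cohomological dimension one \cite{Sch}.

Let $v$ be finite. As $G$ is defined over $\cO_v$, it is enough by \cite[Th.\ 4.8]{CTPS} to show that $E$ is trivial over the completion of $k_v(C)$ at each discrete valuation $w$. This holds by hypothesis if $w$ is nontrivial on $k(C)$.

Otherwise $w$ is given by a closed point of $C_{k_v}$ above the generic point of $C$. Then $E$ extends to the valuation ring, and its special fiber is a $G$-torsor over a $p$-adic field. This fiber is trivial by Kneser's theorem, and we conclude by Hensel's lemma.
\end{proof}

\subsection{An application to embeddings of maximal tori}

\begin{corollary}
Let $C$ be an elliptic curve over $k$ and let $G'$ be a $k(C)$-group of type $E_8$. Assume one of the following conditions.

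\smallskip
{\rm (i)} $\cd(k)\le1$.

{\rm (ii)} $k$ is a number field, and the split torus of rank $8$ embeds in $G'$ over every $k_v(C)$.

\smallskip
\noindent Then every twisted root datum of type $E_8$ over $k(C)$ is the root datum of a maximal torus of $G'$. Moreover, every homogeneous space under $G'$ whose geometric stabilizers are maximal tori has a $k(C)$-point.
\end{corollary}

\begin{proof}
The group $G'$ is split by Theorem \ref{thm_intro}. As $E_8$ has no outer automorphism, every twisted root datum of that type has a unique orientation. The first assertion then follows from \cite{G2,Rg}. The second follows from the identification of such homogeneous spaces with oriented embedding functors \cite{GL}.
\end{proof}

\end{document}
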